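\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\I}{i}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\tc}{\tilde c}
\newcommand{\tg}{\tilde\gamma}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{form}{Formula}
\newtheorem{fact}{Fact}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.}\ \emph{#2}\par\nopagebreak\smallskip\noindent}

\title{Groups generated by three Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, up to isomorphism, only finitely many groups are generated by three Dehn twists, even when the surface is allowed to vary. More precisely, once three curves have been simplified by twisting them about one another, either their intersection numbers are bounded by a universal constant, or every relation between their twists follows from disjointness and braid relations.
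\end{abstract}

\section{Introduction}

The group generated by two Dehn twists can be read off from one intersection number. If $a$ and $b$ are distinct curves on a surface $S$, and $S$ is not a torus with at most one puncture, the possibilities are as follows \cite[Section 3.5]{fm}.

\begin{center}
\begin{tabular}{l|l|l}
$\I(a,b)$ & defining relation & $\langle T_a,T_b\rangle$ \\ \hline
$0$ & disjointness: $T_aT_b=T_bT_a$ & $\Z^2$ \\
$1$ & braid: $T_aT_bT_a=T_bT_aT_b$ & $B_3$ \\
$\geq 2$ & none & $F_2$
\end{tabular}
\end{center}

\noindent The last line is due to Ishida \cite{ish} and Hamidi-Tehrani \cite{ht}. Margalit \cite{mar} and Hamidi-Tehrani \cite{ht} also characterized the lantern relation among equations between a word in two twists and a multitwist. In each of these results, a relation forces the curves into one of a few small configurations.

Farb and Margalit record as an open problem the question of which groups are generated by \emph{three} Dehn twists \cite[Section 3.5]{fm}. Here a relation need not force small intersection numbers, as the triples $(a,b,T_a^nb)$ show. So we first simplify the curves.

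Call two triples of curves \emph{equivalent} if they differ by a sequence of moves, each of which permutes the curves or replaces one of them by its image under a power of the twist about another. Equivalent triples generate the same group. A triple $(a,b,c)$ is \emph{reduced} if $(\I(a,b),\I(a,c),\I(b,c))$ is lexicographically least in its equivalence class. In that case $\I(a,b)\leq\I(a,c)\leq\I(b,c)$.

\begin{thm}[Three-twist presentation]\label{main}
There is a constant $C$, independent of the surface, with the following property. If $(a,b,c)$ is a reduced triple of distinct curves and $\I(b,c)>C$, then the disjointness and braid relations that hold between $T_a$, $T_b$ and $T_c$ give a presentation of $\langle T_a,T_b,T_c\rangle$.
\end{thm}

\noindent The group is therefore one of six Artin groups, the amalgamated subgroup being $\langle T_a\rangle$:

\begin{center}
\begin{tabular}{l|c|c|c}
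 & $\I(a,c)=0$ & $\I(a,c)=1$ & $\I(a,c)\geq2$ \\ \hline
$\I(a,b)=0$ & $\Z\times F_2$ & $\Z^2*_{\Z}B_3$ & $\Z^2*\Z$ \\
$\I(a,b)=1$ & & $B_3*_{\Z}B_3$ & $B_3*\Z$ \\
$\I(a,b)\geq2$ & & & $F_3$
\end{tabular}
\end{center}

\noindent The triples with $\I(b,c)\leq C$ form finitely many configurations, and we obtain:

\begin{thm}[Finiteness]\label{finite}
Up to isomorphism, only finitely many groups are generated by three Dehn twists on an orientable surface of finite type.
\end{thm}

We do not compute $C$, and we do not list the groups that come from the small configurations. These include the lantern, and also some less familiar examples.

\begin{prop}\label{sporadic}
On the twice-punctured torus there are three curves, with pairwise even algebraic intersection numbers, whose twists generate a proper quotient of $\Z^2*\Z$. For no equivalent triple do the disjointness and braid relations give a presentation of this group.
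\end{prop}

\noindent Finiteness is also special to small numbers of twists.

\begin{prop}\label{many}
On each closed surface of genus at least $4$, some fixed number of Dehn twists can generate infinitely many pairwise non-isomorphic groups.
\end{prop}

The closest earlier result is that of Kolay \cite{kol}, who used the same moves to classify the groups generated by three twists on the torus. On general surfaces, sufficient conditions for freeness were known. Hamidi-Tehrani \cite{ht} proved that twists generate a free group if the least and greatest intersection numbers $m>0$ and $M$ satisfy $M\leq m^2/6$. Humphries \cite{hum} and Medeto\u{g}ullar\i--Dalyan--Yurtta\c{s} \cite{mdy} obtained free products from special families of curves. For high powers of twists, Koberda \cite{kob} obtained right-angled Artin groups; see also \cite{run,seo}. Theorem~\ref{main} takes no powers, and puts no condition on the two smaller intersection numbers.

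Our proofs are ping-pong arguments. A single twist is too small for the usual coarse estimates, so we follow individual lifts of curves, in the hyperbolic plane and in Thurston's flat structure \cite{thu}. The amalgams of Section~\ref{bounded} are in the spirit of the combination theorem of Leininger--Reid \cite{lr}.

Section~\ref{prelim} sets up the tools. Sections~\ref{bounded} and~\ref{unbounded} prove Theorem~\ref{main} when $\I(a,c)$ is bounded and unbounded, respectively. Section~\ref{fin} proves Theorem~\ref{finite} and the two propositions. Four lemmas are deferred to Section~\ref{tech}, and Section~\ref{questions} lists some open problems.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

Let $S$ be a connected oriented surface of finite type. A \emph{curve} is an isotopy class of simple closed curves not bounding a disk or a once-punctured disk. We write $H_{ab}=\langle T_a,T_b\rangle$.

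Unless $S$ is the closed torus, give its interior a complete hyperbolic metric without cusps. For a multicurve $e$, an \emph{$e$-line} is a geodesic lift of a component of $e$ to the hyperbolic plane. A \emph{region} is a component of the complement of the $e$-lines.

Let $E$ be an $e$-line and let $\alpha$ generate its stabilizer in $\pi_1(S)$. In each of the two regions next to $E$, the other boundary lines are linearly ordered along $E$, with $L<\alpha L$. A lift of a curve that crosses $E$ crosses one of these lines on each side. We call this pair $(L,R)$ its \emph{strand} at $E$. Strands $(L,R)$ and $(L',R')$ are \emph{linked} if $L<L'$ and $R>R'$, or the reverse. The two lifts then cross, and the first lies between $L'$ and $R'$.

If $\gamma$ and $\delta$ both meet a curve $d$, then $\tw_d(\gamma,\delta)$ is the algebraic intersection number of essential lifts of $\gamma$ and $\delta$ in the annular cover about $d$. It is well defined and additive up to a universally bounded error.

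\subsection{Formulas}

The first formula is from \cite[Expos\'e 4]{flp}. The second is Behrstock's inequality \cite{beh}; Leininger's proof \cite{man} gives a constant independent of $S$.

\begin{form}\label{twist}
For curves $d,\gamma,\delta$ and $n\in\Z$,
\[ \bigl|\I(T_d^n\gamma,\delta)-|n|\I(\gamma,d)\I(d,\delta)\bigr|\leq\I(\gamma,\delta). \]
\end{form}

\begin{form}\label{behr}
There is a universal $K_0$ with the following property. If $d$ meets both $d'$ and $\gamma$, and $|\tw_d(\gamma,d')|\geq K_0$, then $\gamma$ meets $d'$ and $|\tw_{d'}(\gamma,d)|\leq K_0$.
\end{form}

\subsection{Basic facts}

Let $f$ be a multitwist about $e$. For each region $\Omega$ there is a lift $f_\Omega$ that preserves every boundary line of $\Omega$. Suppose $\Omega'$ lies across a line $E$ at which $f$ has exponent $n$. Then $f_\Omega=\alpha^nf_{\Omega'}$, where $\alpha$ is the primitive translation along $E$ to the left, as seen from $\Omega$. In particular, if $f$ is a power of one twist, then $f_\Omega$ moves all points at infinity in the same sense, or not at all; compare \cite{sw}.

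\begin{fact}\label{same}
Suppose lifts $\tg$ and $\tc$ of curves $\gamma$ and $c$ cross the same four consecutive $e$-lines $E_0,\dots,E_3$. Suppose the exponents of $f$ at $E_1$ and $E_2$ are both positive or both negative. Then a lift of $f\gamma$ crosses $\tc$ and lies between $E_0$ and $E_3$.
\end{fact}

\begin{proof}
Let $\Omega$ be the region between $E_1$ and $E_2$. The lift $f_\Omega$ moves $E_0$ and $E_3$ off themselves in the same sense, hence to opposite sides of $\tc$.
\end{proof}

In the next fact, $\tc$ runs from $c^-$ to $c^+$, and $\kappa$ is the primitive translation along $\tc$ in that direction. The $e$-lines crossing $\tc$ are numbered consecutively, so that $\kappa E_i=E_{i+\ell}$ with $\ell=\I(c,e)$.

\begin{fact}\label{run}
Suppose $\tg$ crosses $\tc$, and let $n\neq0$. The ends of $\tg$ can be named $p,q$ so that some lift of $T_c^n\gamma$ has one end between $p$ and $c^-$, and the other between $\kappa q$ and $c^+$. If $\tg$ lies between $E_i$ and $E_j$, with $i<j$, then this lift crosses $E_j,\dots,E_{i+\ell}$.
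\end{fact}

\begin{proof}
Seen from one of the two sides of $\tc$, the map $T_c^n$ shears the far side toward $c^+$. Let $p$ be on the near side, and apply the lift that fixes the region adjacent to $\tc$ on that side. This lift moves $p$ toward $c^-$ and carries $q$ at least as far as $\kappa^{|n|}q$.
\end{proof}

\begin{fact}\label{pp}
Let $H\leq\Mod(S)$, and let $X$ be a set of curves containing $c$. Suppose that
\begin{equation}\label{star}
\I(h\gamma,c)>0\quad\text{and}\quad T_c^nh\gamma\in X \tag{$*$}
\end{equation}
for all $\gamma\in X$, $h\in H\setminus\{1\}$ and $n\neq0$. Then $\langle H,T_c\rangle=H*\langle T_c\rangle$.
\end{fact}

\begin{proof}
An element of the free product is conjugate into a factor, or else to a reduced word $w=T_c^{n_k}h_k\cdots T_c^{n_1}h_1$. In the second case $\I(wc,c)>0$.
\end{proof}

\subsection{The flat structure}\label{flat}

Suppose $z=\I(a,b)>0$. Let $Y$ be a regular neighborhood of $a\cup b$, together with its complementary disks. Let $Q(a,b)$ be the square complex dual to the $a$-lines and $b$-lines. It is CAT(0), since it is simply connected and there are no bigons. Each $a$-line is the midline of a horizontal strip, and each $b$-line of a vertical strip. The strips have width $1$ and period $z$.

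A vertex dual to a compact polygon is a cone point whose angle is a multiple of $\pi$. We call the other vertices \emph{holes}. The link of a hole is a circularly ordered union of copies of $\R$, each parameterized by angle, one for each adjacent lift of $\partial Y$.

The twists $T_a$ and $T_b$ act by shearing the strips, with derivatives
\[ \begin{pmatrix}1&z\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\-z&1\end{pmatrix}, \]
so they preserve geodesics \cite{thu}. Given a hole, each $h\in H_{ab}$ has a lift that fixes it and acts on every line of its link by the same element $\hat h\in\widetilde{\SL}_2(\R)$. Here $\hat T_a$ and $\hat T_b$ are the lifts of the above matrices that have fixed points.

A lift of a curve meeting $a\cup b$ is represented in $Q(a,b)$ by an axis of its stabilizer. We say that a curve \emph{contains} a path if one of these axes does. When an axis meets a hole, it determines a pair of directions $(u,v)$, called a \emph{passage}. This is a \emph{through passage} if $u$ and $v$ are on different lines of the link; through passages correspond to the arcs of the curve outside $Y$. Otherwise it is a \emph{side passage}, and $|u-v|\geq\pi$. Two lifts cross if their axes cross transversely at a nonsingular point, or make strictly interlaced passages at a hole.

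Now let $z\leq2$. Then the only singular points are the holes, and a \emph{saddle connection} is a straight segment between holes. Collapsing the components of $\partial Y$ to marked points gives one of three flat surfaces:
\begin{itemize}
\item a torus with one marked point (always the case when $z=1$);
\item the torus $\R^2/\Lambda$ with marked points $\Z^2/\Lambda$, where $\Lambda=\{(m,n):m+n\text{ even}\}$;
\item the pillowcase $\R^2/(2\Z^2\rtimes\{\pm1\})$, which is the lantern.
\end{itemize}
In the first case a curve meeting $\partial Y$ has no side passages, since simple arcs are straight. In all three cases the image of $H_{ab}$ has finite index in $\SL_2$ of the lattice of marked points.

If $z=1$, then $h\mapsto\hat h$ identifies $B_3$ with the preimage of $\SL_2(\Z)$. If $z=2$, then $H_{ab}$ is the level two subgroup of $\mathrm{PSL}_2(\Z)$. Its cusps are the slopes $0$, $\infty$ and $1$, with stabilizers generated by $T_a$, $T_b$ and $P=T_aT_b$. The eigenvalue of $P$ is $-1$, so no nontrivial power of $\hat P$ fixes a direction. Call $h$ a \emph{twist power} if it is conjugate in $H_{ab}$ to a power of $T_a$ or $T_b$. We conclude:

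\begin{fact}\label{fix}
Let $z\leq2$. If $\hat h$ fixes a direction, then $h$ is hyperbolic or a twist power. If $\hat h$ fixes a horizontal direction, then $h\in\langle T_a\rangle$.
\end{fact}

Finally, still for $z\leq2$, twisting about the core of a cylinder of fixed slope can be read, up to bounded error, from a segment crossing that cylinder. This is because each complementary component of the corresponding maximal strip meets the strip in at most one saddle connection.

\subsection{The setup}

Suppose Theorem~\ref{main} is false. Take a sequence of counterexamples $(a,b,c)$, on varying surfaces, with $x\to\infty$, where
\[ z=\I(a,b)\ \leq\ y=\I(a,c)\ \leq\ x=\I(b,c). \]
Write $G=\langle T_a,T_b,T_c\rangle$. We pass to subsequences freely, and assertions are meant for all sufficiently late terms. Bounds such as $O(1)$ are uniform in the sequence and in the group elements and test curves that appear. We may assume that either $y$ and $z$ are constant, or $y\to\infty$.

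On a torus with at most one puncture we have $\I(T_a^nc,b)=|x\pm nyz|$, so $x\leq yz/2$. If also $z\leq2$, then $y$ is bounded, because $H_{ab}$ has finitely many orbits of curves. So these surfaces occur only when $z\geq3$ and $y\to\infty$. In that case we will use nothing but Formula~\ref{twist}.

\section{Proof of three-twist presentation, $y$ bounded}\label{bounded}

We show that $G=H_{ab}*_{\langle T_a\rangle}H_{ac}$. For $0<\delta\leq1$, let $X_c(\delta)$ be the set of curves having a lift that crosses at least $\delta x$ of the $b$-lines through a single $c$-line. Define $X_b(\delta)$ by exchanging $b$ and $c$. The goal is to find $\epsilon>0$ such that, for each fixed $\delta$,
\begin{equation}\label{goal}
hX_c(\delta)\subset X_b(\epsilon)\qquad\text{for all }h\in H_{ab}\setminus\langle T_a\rangle.
\end{equation}
Steps 1--4 do not use $z\leq y$, so they also hold with $b$ and $c$ exchanged.

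\step{0}{Normalization.}
If $y=0$, then $T_a$ is central and $H_{bc}$ is free of rank two, so $G=\Z\times F_2$. Assume $y>0$. If $z>0$, replace $c$ by some $T_a^mc$ so that $\tw_a(b,c)=O(1)$. This changes neither $H_{ac}$ nor the fact that $x\to\infty$.

Call a crossing of a $b$-line with a $c$-line \emph{inner} if no $a$-line crosses both. The other crossings lift to crossings between essential arcs in the annular cover about $a$. So all but $O(1)$ points of $b\cap c$ are inner.

\step{1}{There is $K$ such that, if $\gamma\in X_c(\delta)$, then $T_a^m\gamma\in X_c(\delta/K)$ for all $m$. If $z>0$, then $\gamma$ and $c$ also contain a common horizontal segment of $Q(a,b)$ of length at least $\delta x/K$.}
Choose lifts $\tg$ and $\tc$ that cross $\delta x$ consecutive $b$-lines within one period of $\tc$. This stretch of $\tc$ has $O(1)$ non-inner crossings and meets $O(1)$ of the $a$-lines. So it includes consecutive $b$-lines $B_1,\dots,B_k$, with $k$ at least a definite fraction of $\delta x$, whose crossings with $\tc$ are inner and lie in one region $\Omega$ of the complement of the $a$-lines.

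Define the \emph{exit} of a point at infinity to be the boundary line of $\Omega$ behind which it lies, or the point itself if it is a limit point of $\Omega$. Let $A$ be an $a$-line that is the exit of an end of some $B_i$. Then $\tc$ is disjoint from $A$, and from its own translates along $A$. Hence $\tc$ crosses at most $z$ of the $b$-lines through $A$.

It follows that for $z<i\leq k-z$ the two exits of $B_i$ strictly separate the two exits of $\tg$. The lift of $T_a^m$ fixing $\Omega$ preserves exits, which proves the first claim. If $z>0$, then $\tg$ crosses such a $B_i$ without crossing either of its exits. Its axis therefore traverses the horizontal edge dual to $B_i\cap\Omega$. So does the axis of $\tc$.

\step{2}{Statement \eqref{goal} holds for $h=T_a^mT_b^nT_a^{m'}$ with $n\neq0$.}
By Step 1 we may take $h=T_b^n$. Work in $Q(b,c)$, with $b$ horizontal. An axis of $\gamma$ crosses six consecutive strips that are also crossed by a vertical line $\tc$. Two adjacent strips meet in a segment of length at most $x$; otherwise their primitive translations would agree on an edge, and so be equal. The axis passes through each of these five segments, at horizontal distance at most $x$ from $\tc$.

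So in one of the four middle strips its horizontal displacement, measured in the direction of the shear $T_b^n$, is at least $-x/2$. After the shear it is at least $x/2$. Thus $T_b^n\gamma\in X_b(1/3)$. This settles the case $z=0$.

\step{3}{Statement \eqref{goal} holds when $z\geq3$.}
By Step 2 we may write $h=T_a^mT_b^nh'$ as a reduced word, with $n\neq0$, where $h'$ begins with a power of $T_a$ and involves $T_b$. By Step 1, $\gamma$ contains a horizontal edge $\sigma$. Follow the vector $(p,q)$ of $\sigma$ through the syllables of $h'$. By induction, $|q|\geq2|p|>0$ after each power of $T_b$, and $|p|\geq(z-\frac12)|q|>0$ after each later power of $T_a$. So $h'\sigma$ has slope less than $1$ in absolute value, and its first trip across the cylinder of $a$ visits all $z$ squares.

Let $f$ be any of the $z$ horizontal edges of the quotient. Choose a square that does not have $f$ as a side. Then $h'\sigma$ crosses the cylinder of $b$ through this square, and is disjoint from $f$ on that crossing. Therefore $T_b^nh'\sigma$ crosses the interior of $f$ transversely, and so does $h\sigma$. By Step 1, applied to $c\in X_c(1)$, we can choose $f$ so that $c$ traverses it at least $x/Kz$ times. Hence $h\gamma\in X_b(1/Kz)$.

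\step{4}{Statement \eqref{goal} holds when $z=1$ or $2$.}
By Fact~\ref{fix}, $\hat h$ turns the horizontal directions through an angle $\theta\neq0$. If $z=2$, then $\theta\notin\pi\Z$. Consider two kinds of features of $c$:
\begin{enumerate}
\item[(I)] a horizontal saddle connection $\sigma$ having, at each end, a through passage to another horizontal saddle connection;
\item[(II)] a side passage between horizontal saddle connections.
\end{enumerate}
The \emph{type} of a feature is the image in the quotient of $\sigma$, or of the side passage. A side passage of a simple curve has angle at most $2\pi$, so there are boundedly many types. Pass to a subsequence in which each type occurs either $o(x)$ times or at least $2\epsilon x$ times, for a fixed $\epsilon>0$. By Step 1, $\gamma$ contains a feature whose type occurs at least $2\epsilon x$ times.

Suppose it is of kind (II), so that $z=2$. After a deck rotation about the hole we may assume $0<|\theta|<\pi$. The image passage is then interlaced with the original one. So a lift of $h\gamma$ crosses all the $c$-lines making this passage.

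Suppose it is of kind (I). Fix a lift of $\sigma$, and let $\tc$ be the $c$-line sharing the feature with $\tg$. Consider the $c$-lines along this lift of $\sigma$ that have through passages at both of its ends. At one end, let $(u,v)$ be the passage of $\tc$, with $u$ pointing along $\sigma$. Its image is $(u+\theta,v+\theta)$. This is interlaced with every through passage $(u,v')$ for which $v'$ comes no later than $v$, starting from $u$ in the sense of $\theta$. So one lift of $h\gamma$ crosses $\tc$ and all of our $c$-lines on one side of $\tc$. The same argument at the other end of $\sigma$ gives a lift crossing those on the other side. One of the two lifts crosses at least $\epsilon x$ of them.

In both cases these $c$-lines share a horizontal edge, so they cross a common $b$-line.

\step{5}{$G=H_{ab}*_{\langle T_a\rangle}H_{ac}$.}
Take $\epsilon$ to work for both $b$ and $c$, and set $\delta=\epsilon$. An element of the amalgam is conjugate into a factor, or to a reduced word $w$ that begins and ends in $H_{ab}\setminus\langle T_a\rangle$. Since $c\in X_c(\epsilon)$, we get $wc\in X_b(\epsilon)$. So $\I(wc,c)>0$, and $w\neq1$ in $G$. The triple is not a counterexample.

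\section{Proof of three-twist presentation, $y$ unbounded}\label{unbounded}

Now $y\to\infty$. Write $H=H_{ab}$. We show that $G=H*\langle T_c\rangle$. Steps 1--2 treat $z\geq3$, Steps 3--4 treat $z=0$, and Steps 5--7 treat $z=1,2$. Because the triple is reduced,
\begin{equation}\label{red}
\I(T_a^nc,b)\geq x\ \text{ for all }n,\qquad \I(c,a')\geq y\ \text{ for all }a'\in Ha\cup Hb.
\end{equation}

\step{1}{For $z\geq3$, a lower bound on $N(h)=\I(hc,c)$.}
Write $h=T_{e_k}^{n_k}\cdots T_{e_1}^{n_1}\neq1$, where the $e_j$ alternate between $a$ and $b$. Let $c_j$ be the image of $c$ after the first $j$ syllables, and put
\[ u_j=\I(c_j,e_j),\qquad \lambda_j=|n_j|u_j,\qquad V(h)=\sum_{j=1}^k\lambda_j\I(e_j,c)\geq y^2. \]
We claim that $N(h)\geq V(h)/40$. By Formula~\ref{twist}, for every curve $\delta$,
\begin{equation}\label{iter}
\bigl|\I(c_l,\delta)-\lambda_l\I(e_l,\delta)\bigr|\leq\I(c,\delta)+\sum_{j<l}\lambda_j\I(e_j,\delta).
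\end{equation}
Continue the alternation to define $e_0$, and set $u_0=\I(c,e_0)$. Formula~\ref{twist} gives $|u_{j+1}-z\lambda_j|\leq u_{j-1}$, and \eqref{red} gives $u_2\geq u_0$. By induction,
\[ \lambda_1\geq y,\qquad \lambda_2\geq\tfrac32\lambda_1,\qquad \lambda_{j+1}\geq\tfrac73\lambda_j\ \ (j\geq2),\qquad \sum_{j<l}\lambda_j\leq\tfrac34\lambda_l. \]
If $k=1$, then $N(h)=V(h)$. If $e_k=b$, then \eqref{iter} gives $N(h)\geq\lambda_kx/4\geq V(h)/7$.

Otherwise let $l=k-1$, $\delta=T_a^{-n_k}c$ and $x'=\I(\delta,b)$. We have $x'\geq x$ and $x'\geq|n_k|yz-x$, so $x'\geq|n_k|yz/2$. Hence $\I(a,\delta)\leq\frac23x'$ and $\I(c,\delta)\leq\frac23x'y$. Divided by $\lambda_lx'$, the right side of \eqref{iter} is at most
\[ \tfrac23\ \ (l=1),\qquad \tfrac49+\tfrac49\ \ (l=2),\qquad \tfrac4{21}+\tfrac37\bigl(\tfrac23+\tfrac34\bigr)\ \ (l\geq3). \]
Each of these is at most $\frac89$, so $N(h)\geq\lambda_lx'/9$. Since $u_k\leq(z+1)\lambda_l$, we also have $V(h)\leq(\frac74+\frac83)\lambda_lx'$. The claim follows.

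\step{2}{The theorem holds when $z\geq3$.}
Let $h,h'\neq1$. Applying \eqref{iter} to both, and then Step 1, we get
\[ \I(hc,h'c)\leq V(h)+V(h')+\frac z{xy}V(h)V(h')\leq\frac{4800}{y}N(h)N(h'). \]
So for large $y$ we have $N(h)\geq6$ and $N(hh')\leq N(h)N(h')/6$. The rest is Hamidi-Tehrani's freeness argument \cite{ht}, applied to the orbit $Hc$.

Given $h_j\neq1$ and $m_j\neq0$, set $\gamma_0=c$ and $\gamma_j=T_c^{m_j}h_j\gamma_{j-1}$. Set $\mu_0=1$ and $\mu_j=|m_j|\I(\gamma_j,c)$. Formula~\ref{twist} gives
\[ \mu_{j+1}\geq\mu_jN(h_{j+1})-\sum_{i<j}\mu_iN(h_{j+1}\cdots h_{i+1}). \]
Suppose $\mu_{i+1}\geq\frac12\mu_iN(h_{i+1})$ for all $i<j$. Then the $i$th term of the sum is at most $3^{i-j}\mu_jN(h_{j+1})$, so the same inequality holds for $i=j$. Thus $\I(\gamma_j,c)>0$ for all $j\geq1$, and $G=H*\langle T_c\rangle$.

\step{3}{The theorem holds when $z=0$, unless $c$ is almost periodic.}
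Let $e=a\cup b$. Number the $e$-lines $E_i$ along $\tc$, and regard $i$ as a position on $c$. A \emph{window} of $\gamma$ is an interval of positions whose lines are all crossed by one lift of $\gamma$. Call $i$ \emph{regular} if $E_{i+1}$ and $E_{i+2}$ cover different curves and some deck transformation takes $(E_i,E_{i+1},E_{i+2})$ to $(E_{i+2},E_{i+3},E_{i+4})$. Call $c$ \emph{almost periodic} if all irregular positions lie in an interval of length $10$.

Assume $c$ is not almost periodic. Let $X$ be the set of curves that have a window with at least $y/3$ lifts of $a$, a window with at least $y/3$ lifts of $b$, and a window $[i,i+4]$ with $i$ irregular. We check \eqref{star}.

Let $h$ be a power of $T_a$; powers of $T_b$ are handled in the same way. In a window of $\gamma$ choose two quadruples of consecutive $a$-lines, separated by at least ten $a$-lines in both directions around $c$. Apply Facts~\ref{same} and~\ref{run} to each. This gives two windows of $T_c^nh\gamma$ that cover $c$, with overlaps of length at least $5$. So \eqref{star} holds.

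Now suppose both exponents of $h$ are nonzero, and use the irregular window $[i,i+4]$. We claim that a lift of $h\gamma$ crosses $\tc$ between some $E_j$ and $E_{j+3}$. If two consecutive lines among $E_{i+1},E_{i+2},E_{i+3}$ cover the same curve, this is Fact~\ref{same}. Otherwise $E_{i+1}$ and $E_{i+3}$ cover the same curve. The strands of $\tc$ at these two lines are not related by a deck transformation, since $i$ is irregular and no deck transformation exchanges the sides of $E_{i+2}$.

Move both strands to one line. Choose the generator $\alpha$ of its stabilizer so that a lift of $h$ acts by $(L,R)\mapsto(L,\alpha^mR)$ with $m>0$. Strands of $c$ are never linked, so after translating we have
\[ (L,R)\leq(L',R')\leq(\alpha L,\alpha R) \]
in both coordinates, and these three pairs are distinct. If $L<L'$ and $R'<\alpha R$, then the image of $(L,R)$ is linked with $(L',R')$. If not, then $L'<\alpha L$ and $R<R'$, and the image of $(L',R')$ is linked with $(\alpha L,\alpha R)$. This proves the claim.

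By Fact~\ref{run}, $T_c^nh\gamma$ has a window that misses at most two positions. So \eqref{star} holds.

\step{4}{The theorem holds when $z=0$ and $c$ is almost periodic.}
The deck transformations at consecutive regular positions agree on two lines, so they are equal. Their common axis covers a curve $d$ that meets $a$ once and $b$ once. It is simple, because its two arcs are parallel to arcs of $c$. The line $\tc$ follows this axis for $y-O(1)$ periods and does not cross its own translates. So $c$ meets $d$, and $|\tw_d(c,a)|\to\infty$.

Let $\psi=T_aT_b^{-1}$. By the braid relation, $T_ad=T_d^{-1}a$ and $T_bd=T_d^{-1}b$. Hence $\psi d$ and $\psi^{-1}d$ are disjoint from $d$ and distinct from it. For every other $h\neq1$ we have $\I(hd,d)>0$: either Fact~\ref{same} applies, or an exponent has absolute value at least $2$ and a strand of $hd$ is linked with a strand of $d$.

Cut a neighborhood of $a\cup d\cup b$ along $d$. The result is a four-holed sphere, which $\psi d$ and $\psi^{-1}d$ fill because they intersect. So $c$ meets one of them. Exchanging $a$ and $b$ if necessary, assume that $c$ meets $d'=\psi^{-1}d$.

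A curve that twists many times about $hd$, relative to $a$, follows $hd$ across many $e$-lines. For $h\neq1$ the strands of $hd$ differ from those of $d$. Therefore $\tw_{d'}(c,a)=O(1)$, and $\tw_d(hd,a)=O(1)$ whenever it is defined.

Let $X$ be the set of curves that are near $c$ at both $d$ and $d'$, in the sense of Lemma~\ref{annuli} for the multicurve $d\cup d'$. For $\gamma\in X$, $\tw_d(\gamma,a)$ is large and $\tw_{d'}(\gamma,a)$ is bounded. Then:
\begin{itemize}
\item if $h=\psi^{-1}$, then $\tw_{d'}(h\gamma,a)$ is large;
\item if $h=\psi$, then $\tw_d(h\gamma,a)$ is bounded;
\item for other $h\neq1$, $\tw_d(\gamma,h^{-1}d)$ is large, so $\tw_d(h\gamma,hd)$ is bounded by Formula~\ref{behr}, and $\tw_d(h\gamma,a)$ is again bounded.
\end{itemize}
In each case $h\gamma$ twists a large amount relative to $c$ about $d$ or $d'$. Lemma~\ref{annuli}(1) gives \eqref{star}.

\step{5}{A dichotomy when $z=1$ or $2$.}
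We are free to replace $c$ by any curve in $Hc$, since we will use only the second half of \eqref{red}. The saddle connections of $c$ have disjoint interiors. If the determinants of pairs of their vectors are bounded, then an element of $H$ makes the vectors themselves bounded, because $H$ has finite index. This case is Step 6.

Otherwise, by Lemma~\ref{disjoint}, the flat surface is the torus with two marked points. After applying $H$, the curve $c$ crosses the two cylinders of slope $1$ along vectors $(t+1,t)$ and $(t'+1,t')$, with $|t-t'|\to\infty$. This case is Step 7.

\step{6}{The theorem holds when the saddle connections of $c$ are bounded.}
We first make two counts. Both are uniform in the slope, because only finitely many slopes occur in $c$.

For $a'\in Ha\cup Hb$, the number of saddle connections of $c$ not parallel to $a'$ tends to infinity, by \eqref{red}. Each of them crosses an $a'$-line.

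For $h$ not a twist power, the number of passages of $c$ that are suitable for $h$, in the sense of Lemma~\ref{passage}, also tends to infinity. Indeed, all passages are suitable unless there are at least two marked points and $h$ fixes a slope in the orbit of $1$. In that case the cylinder cores of this slope cut $Y$ into pairs of pants. Suppose the number of suitable passages stayed bounded. Then $c$ would meet $\partial Y$ and these cores boundedly often, with bounded twisting about the cores. By Dehn--Thurston coordinates, $\I(c,a)$ would be bounded, contradicting \eqref{red}.

Let $\rho$ be the constant of Lemma~\ref{loss}. Let $X$ be the set of curves $\gamma$ that contain two subpaths of $c$ which together cover all but at most $2\rho+2$ saddle connections of $c$. We check \eqref{star}.

If $h$ is not a twist power, then $\gamma$ contains a suitable passage. By Lemma~\ref{passage}, an axis of $h\gamma$ crosses $\tc$ at a single point. By Lemma~\ref{loss}, $T_c^nh\gamma\in X$.

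If $h=T_{a'}^m$, then a subpath of $c$ contained in $\gamma$ has many saddle connections not parallel to $a'$. In this subpath choose two quadruples of consecutive $a'$-lines, separated by more than $2\rho+2$ saddle connections in both directions around $c$. Apply Fact~\ref{same} and Lemma~\ref{loss} to each. This gives two subpaths contained in $T_c^nh\gamma$ that cover $c$.

\step{7}{The theorem holds in the remaining case.}
Let $d$ and $d'$ be the cores of the cylinders of slope $1$. For a curve $\gamma$ meeting both, put
\[ \Delta(\gamma)=\tw_d(\gamma,a)-\tw_{d'}(\gamma,a). \]
Then $|\Delta(c)|\to\infty$, while $\Delta=O(1)$ on straight closed geodesics. The element $P=T_aT_b$ exchanges $d$ and $d'$. Its square is a multitwist about $e=d\cup d'\cup\partial Y$ with exponent $-4$ at $d$ and $d'$; this is Hamidi-Tehrani's relation \cite{ht}.

Let $X$ be the set of curves that are near $c$ at both $d$ and $d'$, in the sense of Lemma~\ref{annuli} for $e$. Let $\gamma\in X$. If $h$ is a nontrivial even power of $P$, then Lemma~\ref{annuli}(2), applied at $d$ and at $d'$, gives \eqref{star}. If $h$ is an odd power of $P$, then $\Delta(h\gamma)=-\Delta(c)+O(1)$.

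If $h\notin\langle P\rangle$, then $h^{-1}d$ and $h^{-1}d'$ are parallel straight geodesics transverse to $d$. So for some $d_1\in\{d,d'\}$, both $\tw_{d_1}(\gamma,h^{-1}d)$ and $\tw_{d_1}(\gamma,h^{-1}d')$ are large. By Formula~\ref{behr}, $h\gamma$ meets $d$ and $d'$, with bounded twisting about each relative to $hd_1$. Hence $\Delta(h\gamma)=O(1)$.

In the last two cases $\Delta(h\gamma)-\Delta(c)$ is large, and Lemma~\ref{annuli}(1) gives \eqref{star}. So no sequence of counterexamples exists, and Theorem~\ref{main} is proved.

\section{Proof of finiteness, and two examples}\label{fin}

\begin{proof}[Proof of Theorem~\ref{finite}]
We may assume the triple is reduced. By Theorem~\ref{main} and the classification for two twists, we may also assume that the curves are distinct and cross at most $3C$ times in all. Add at most two arcs to make their union connected, take a regular neighborhood, and fill in the complementary disks. This gives a subsurface $W$. Up to homeomorphism, there are finitely many possibilities for $(W,a,b,c)$.

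The kernel of $\Mod(W)\to\Mod(S)$ is determined by which components of $\partial W$ bound once-punctured disks and which pairs bound annuli \cite[Theorem 3.18]{fm}. So each possibility gives finitely many groups.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sporadic}]
The pure mapping class group of the twice-punctured torus is the group of automorphisms of $F_2=\langle u,v\rangle$ of determinant one. Nielsen transvections are Dehn twists or their inverses. Let $w=v^{-2}u$, and define
\[ \tau_1:(u,v)\mapsto(u,uv),\qquad \tau_2:(u,v)\mapsto(u,vu),\qquad \tau_3:(w,v)\mapsto(w,vw). \]
Then $\tau_1$ commutes with $\tau_2$, and $\psi=\tau_1\tau_2^{-1}$ is conjugation by $u$. One computes
\[ \tau_3^{-1}(u)=vu^{-1}v^3,\qquad \tau_1\tau_3(u)=v^{-3}u^{-1}v^{-1}. \]
Their product $vu^{-2}v^{-1}$ is fixed by $\tau_2$. Hence
\[ \bigl[\,\tau_2,\ (\tau_3^{-1}\psi\tau_3)(\tau_1\tau_3\psi\tau_3^{-1}\tau_1^{-1})\,\bigr]=1. \]
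This relation fails in $\Z^2*\Z$. That group is Hopfian, so $G=\langle\tau_1,\tau_2,\tau_3\rangle$ is not isomorphic to it.

The three curves are homologous modulo $2$ in the closed torus, so no equivalent triple satisfies a braid relation between distinct twists. No twist of an equivalent triple is central in $G$, as one sees in $\SL_2(\Z)$. Since $G$ contains $\Z^2$, the only possible presentation by disjointness relations is that of $\Z^2*\Z$, which we have excluded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{many}]
Let $\mathcal I$ be the Torelli group and $\mathcal K$ the subgroup generated by separating twists. In genus $g\geq4$, finitely many such twists generate $\mathcal K$ \cite{cep}. The quotient $U=\mathcal I/\mathcal K$ is a lattice in an irreducible representation of $\mathrm{Sp}_{2g}$, on which $-1$ acts by $-1$ \cite{joh}.

Let $\mathcal H$ be the centralizer of a hyperelliptic involution $\iota$. It is generated by $2g+1$ twists, and its image in $\mathrm{Sp}_{2g}(\Z)$ has finite index \cite{aca}. Since $\iota$ acts on $U$ by $-1$, we have $\mathcal H\cap\mathcal I\subset\mathcal K$.

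Fix $f\in\mathcal I\setminus\mathcal K$, and let $G_m=\langle\mathcal K,\mathcal H,f^m\mathcal Hf^{-m}\rangle$ for $m\geq1$. This group is generated by a number of twists independent of $m$. The image of $G_m\cap\mathcal I$ in $U$ lies in $mU$. It contains the nonzero class of $[f^m,\iota]$ and is $\mathcal H$-invariant, so it has finite index. Thus $G_m$ has finite index at least $m$ in $\Mod(S)$. The Euler characteristic of $\Mod(S)$ is nonzero \cite{hz}, so the Euler characteristics of the $G_m$ are unbounded.
\end{proof}

\section{Technical lemmas}\label{tech}

For Lemma~\ref{annuli}, let $d$ be a component of a multicurve $e$. Say that $\gamma$ is \emph{near $c$ at $d$} if, at some $d$-line, $\gamma$ and $c$ have strands $(L,R)$ and $(L',R')$ with
\[ \alpha^{-1}L'\leq L\leq\alpha L',\qquad \alpha^{-1}R'\leq R\leq\alpha R'. \]
In that case $\tw_d(\gamma,c)$ is universally bounded.

\begin{lem}\label{annuli}
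Suppose $c$ meets distinct components $d$ and $d'$ of $e$, and let $n\neq0$.
\begin{enumerate}
\item[(1)] If $|\tw_d(\gamma,c)|$ exceeds a universal constant, then $\I(\gamma,c)>0$, and $T_c^n\gamma$ is near $c$ at both $d$ and $d'$.
\item[(2)] Suppose $\gamma$ is near $c$ at $d$, and $f$ is a multitwist about $e$ whose exponent at $d$ has absolute value at least $4$. Then $\I(f\gamma,c)>0$, and $T_c^nf\gamma$ is near $c$ at $d'$.
\end{enumerate}
\end{lem}

\begin{proof}
We first claim that if $\tg$ and $\tc$ have linked strands at $E_0$, then $T_c^n\gamma$ is near $c$ at each of $E_1,\dots,E_{\ell-1}$. The lift given by Fact~\ref{run} crosses all these lines. So we need only locate the line $L$ that it crosses just before $E_1$; the other end is symmetric.

The line $\tg$ passes through the region between $E_0$ and $E_1$, from $E_0$ to a line $F\neq E_1$. By Fact~\ref{run}, $L$ lies weakly between $E_0$ and $F$ in the order along $E_1$. Since $\tg$ does not cross its own translates along $E_1$, the line $F$ is within one period of $E_0$ in that order. This proves the claim.

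For (2), choose $\alpha$ so that $f\gamma$ has a strand $(L,\alpha^mR)$ with $m\geq4$. This strand is linked with $(\alpha^2L',\alpha^2R')$, and the claim applies.

For (1), $\tg$ crosses many translates of $\tc$ along a $d$-line $E_0$. So we may assume that its strand is linked with those of both $\tc$ and $\alpha\tc$. The claim gives nearness at $d'$, and also at $d$ if $\I(c,d)\geq2$.

If $\I(c,d)=1$, then $\tc$ and $\alpha\tc$ bound a common region of the complement of the $c$-lines. The lift of $T_c^n$ fixing this region pushes the two ends of $\tg$ at least a full period along $\tc$ and $\alpha\tc$, in opposite directions. Since $\ell\geq2$, the new strand at $E_0$ is $(E_{-1},\alpha E_1)$ or $(\alpha E_{-1},E_1)$.
\end{proof}

In the remaining lemmas $z$ is $1$ or $2$. Determinants are normalized so that the lattice of marked points has covolume one.

\begin{lem}\label{disjoint}
Consider a family of saddle connections with disjoint interiors. On the torus with one marked point, their pairwise determinants have absolute value at most $1$. On the pillowcase, they have absolute value at most $2$. On the torus with two marked points, the family lies in a triangulation consisting of either
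\begin{enumerate}
\item[(i)] two loops at one marked point, whose vectors $w_1,w_2$ are a basis of $\Lambda$, and four edges with vectors $(\pm w_1\pm w_2)/2$; or
\item[(ii)] two parallel loops, one at each marked point, and two edges across each of the two cylinders that they bound.
\end{enumerate}
The slopes of the loops are in the $H$-orbit of $1$.
\end{lem}

\begin{proof}
The first statement is standard. On the pillowcase, saddle connections lift to closed geodesics of the covering torus. Two nonparallel ones meet $|\det|$ times, and at most twice at marked points.

In the last case, extend the family to a triangulation. It has four triangles, each of area $1/2$, so the sides of each triangle represent the three nonzero classes modulo $2$. The loops are the edges of class $(1,1)$, so there are exactly two. If they are based at different points, they are disjoint and hence parallel. Otherwise they cut the torus into a parallelogram with the other marked point at its center.
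\end{proof}

From now on $c$ is a curve with more than two saddle connections. A passage of $c$ is \emph{suitable} for $h$ unless it is a side passage both of whose directions have slopes fixed by $h$.

\begin{lem}\label{passage}
Suppose $h\in H$ is not a twist power. Suppose $\gamma$ contains consecutive saddle connections $\sigma,\sigma'$ of $c$ whose passage is suitable for $h$. Then an axis of $h\gamma$ crosses an axis of $c$ and meets it in a single point.
\end{lem}

\begin{proof}
First suppose that $h$ is hyperbolic and that its eigenslopes separate the slopes of $\sigma$ and $\sigma'$. We claim that one of $h\sigma,h\sigma'$ crosses one of $\sigma,\sigma'$ at an interior point. If not, Lemma~\ref{disjoint} applies to these four saddle connections, which have four distinct slopes. The vectors $s,s'$ of $\sigma,\sigma'$ satisfy
\begin{equation}\label{trace}
\det(hs,s')+\det(s,hs')=\tr(h)\det(s,s').
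\end{equation}
This is impossible on the torus with one marked point, where $|\tr h|\geq3$, and on the pillowcase, where $|\tr h|\geq6$.

On the torus with two marked points, $h$ preserves classes modulo $2$. This rules out (i). It also shows that in (ii) our four saddle connections are the four edges across the cylinders, with $\sigma$ and $h\sigma$ in different cylinders. If $\sigma$ shares a cylinder with $h\sigma'$, then both terms on the left of \eqref{trace} are $\pm1$, a contradiction. If $\sigma$ shares a cylinder with $\sigma'$, orient both away from the same marked point. Then $s-s'$ and $h(s-s')$ are both parallel to the loops, which is impossible for hyperbolic $h$. This proves the claim.

Now let $(u,v)$ be the passage, and suppose it is a through passage. If $\hat h$ moves $u$ and $v$ strictly in the same sense, then $(\hat hu,\hat hv)$ is interlaced with $(u,v)$. Otherwise $\hat h$ has a fixed point, so $h$ is hyperbolic by Fact~\ref{fix}. It moves $u$ and $v$ in opposite senses, and the claim applies.

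Suppose finally that it is a side passage, with $u<v$. Then $z=2$. Using deck rotations, we may replace $\hat h$ by any map $g=\hat h+2\pi k$. If $v-u=\pi$, then $h$ does not fix the common slope, so we can arrange $0<|gu-u|<\pi$. The two passages are then interlaced.

If $v-u>\pi$, choose $g$ so that the open intervals $(u,v)$ and $(gu,gv)$ overlap. Either the passages are interlaced, or one interval contains the other and $g$ has a fixed point. In the latter case, if $h$ is hyperbolic, then $g$ moves $u$ and $v$ in opposite senses and the claim applies. If $h$ is parabolic, it is conjugate to an even power of $P$, so it performs at least two full twists on each cylinder of its fixed slope. By suitability, $\sigma$ or $\sigma'$ crosses one of these cylinders, and therefore crosses its own image.
\end{proof}

\begin{lem}\label{loss}
There is a number $\rho$, depending only on a bound for the lengths of the saddle connections of $c$, with the following property. Suppose an axis of $\gamma$ crosses the axis $\tc$, meeting it in a point or segment $J$. Then for $n\neq0$, the curve $T_c^n\gamma$ contains the part of $\tc$ between $J$ and $\kappa J$, except for at most $\rho$ saddle connections at each end.
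\end{lem}

\begin{proof}
The axis $\tc$ cannot make three consecutive passages with angle exactly $\pi$ on the same side. If it did, it would run along the boundary of a flat strip for more than a period, without entering the strip, and so it would cross one of its translates. Any other side passage with its finite angle on that side has angle at least $\pi+\epsilon$, where $\epsilon>0$ depends only on the length bound.

Let $p,q$ be as in Fact~\ref{run}, and let $w$ be a hole of $\tc$ beyond $J$. Suppose that the geodesic from a point of $\tg$ to $w$ meets $\tc$ only at $w$. Together with parts of $\tg$ and $\tc$, it bounds a flat disk with three corners. The passages of $\tc$ between $J$ and $w$ are then side passages facing this disk. By Gauss--Bonnet, their angles exceed $\pi$ by at most $\pi$ in total. By the first paragraph, this bounds their number.

So once $w$ is $\rho$ saddle connections beyond $J$, for a suitable $\rho$, the geodesic from $p$ to $w$ arrives along $\tc$. Likewise the geodesic from $\kappa q$ arrives along $\tc$ at the hole $w'$ that is $\rho$ saddle connections before $\kappa J$. We may assume that $w$ precedes $w'$.

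The rays from $w'$ to $p$ and to $c^-$ both pass through $w$. By planarity and uniqueness of geodesics, so does the geodesic from $w'$ toward any point between $p$ and $c^-$. Similarly, the geodesic from $w$ toward any point between $\kappa q$ and $c^+$ passes through $w'$. By Fact~\ref{run}, $T_c^n\gamma$ contains $[w,w']$.
\end{proof}

\section{Questions}\label{questions}

\paragraph{The exceptional groups} What is the least possible $C$, and which groups arise from the configurations below it? We do not know whether all of them are finitely presented. We have not found a presentation even for the group in Proposition~\ref{sporadic}.

\paragraph{Multitwists} In the setting of Theorem~\ref{main}, is every multitwist in $\langle T_a,T_b,T_c\rangle$ conjugate into $H_{ab}$ or $H_{ac}$? This would extend the lantern characterizations of \cite{ht,mar} to words in three twists, outside finitely many configurations.

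\paragraph{Four twists} What is the least $n$ for which $n$ Dehn twists generate infinitely many groups, up to isomorphism? By Proposition~\ref{many} it exists, and by Theorem~\ref{finite} it is at least $4$.

\end{document}
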